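\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\N{\mathbb N}
\def\Z{\mathbb Z}
\def\F{\mathbb F}
\def\x{\mathbf x}
\def\L{\mathcal L}
\DeclareMathOperator\Div{div}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\End{End}
\DeclareMathOperator\GL{GL}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\title{Counting Lagrangian self-expanders in $\C^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every graded Lagrangian cone in $\C^2$ with embedded link is the asymptotic cone of only finitely many Lagrangian self-expanders. Their number, sorted by Euler characteristic and counted without signs, is a Legendrian isotopy invariant of the link. We compute it for any number of planes meeting pairwise with index one. Such a union always has a connected self-expander, and at most one embedded one.
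\end{abstract}

\section{Introduction}

A self-expander is a submanifold $L\subset\C^n$ with $H=\x^\perp$. If it is asymptotic to a cone $C$, then $\sqrt{2s}\,L$ is a mean curvature flow with initial condition $C$. Zero-Maslov class self-expanders are therefore the models for starting Lagrangian mean curvature flow at a conical singularity. They have this role in Joyce's programme \cite{Jo2} and in the short time existence theorem of Begley and Moore \cite{BM}. One would like to know, for a given cone, whether there are any and how many.

Explicit Lagrangian self-expanders were found in \cite{An,LW,CL,JLT}. In particular, Joyce, Lee and Tsui \cite{JLT} constructed one asymptotic to a pair of transverse planes. Lotay and Neves \cite{LN} proved that it is unique when $n=2$. Imagi, Joyce and Oliveira dos Santos \cite{IJO} did so for $n\geq3$, answering a question from \cite{Ne}. Chau, Chen and He \cite{CCH} proved existence and uniqueness among entire graphs satisfying a Hessian bound. We know of no earlier existence or uniqueness theorem for connected zero-Maslov class self-expanders in $\C^2$ with three or more planar ends.

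In this paper $n=2$ and the cone is arbitrary. A \emph{graded cone} is the cone $C$ over a smooth closed embedded Legendrian link $\Lambda\subset S^3$, together with an orientation and a real-valued Lagrangian angle $\theta_C$. We give the space of graded cones the $C^\infty$ topology of their links. Two graded cones are \emph{isotopic} if a path joins them.

\begin{dfn}\label{def}
A \emph{self-expander} is a proper branched Lagrangian immersion $\x:\Sigma\to\C^2$ of a possibly disconnected surface with $H=\x^\perp$, together with a real-valued Lagrangian angle $\theta$, such that $(\x,\theta)$ is injective off a discrete set. We identify it with the image $L$ of $(\x,\theta)$ in $\C^2\times\R$. It is \emph{regular} if $(\x,\theta)$ is an embedding, and we then write $\chi(L)=\chi(\Sigma)$. It is \emph{asymptotic to $C$} if
$$\lim_{s\to0}2s\int_\Sigma\phi(\sqrt{2s}\,\x,\theta)\,dA=\int_C\phi(\x,\theta_C)\,dA$$
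for all bounded continuous $\phi$ which vanish for large $|\x|$.
\end{dfn}

Thus a regular self-expander is smoothly immersed in $\C^2$, and its sheets may cross only where their angles differ. We call a cone \emph{regular} if all self-expanders asymptotic to it are regular.

\begin{thma}
Let $C$ be a graded cone in $\C^2$.
\begin{itemize}
\item[(i)] Only finitely many self-expanders are asymptotic to $C$. Each has a nonzero multiplicity $m_L\in\N[z,z^{-1}]$, and $m_L=z^{-\chi(L)}$ if $L$ is regular.
\item[(ii)] The polynomial $N_C(z)=\sum_Lm_L$ depends only on the isotopy class of $C$.
\item[(iii)] Regular cones form an open and dense set.
\end{itemize}
\end{thma}

So isotopic regular cones have exactly the same number of self-expanders of each Euler characteristic. If one cone in an isotopy class has a self-expander, then all do. The multiplicity of a singular self-expander records the regular ones into which it splits when the cone is perturbed. It is given by formula \eqref{mult}.

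We now turn to planes. Two transverse graded planes meet with \emph{index one} if, in suitable unitary coordinates, they are $\R^2$ and $\mathrm{diag}(e^{i\phi_1},e^{i\phi_2})\R^2$ with $\phi_1,\phi_2\in(0,\pi)$, and their angles satisfy $\theta_2-\theta_1=\phi_1+\phi_2-\pi$. This is how the two ends of a Joyce--Lee--Tsui annulus are graded. It also holds for every pair of planes in a configuration close to a special Lagrangian union of distinct planes.

Let $T_w$, $w\in S_k$, be the standard basis of the Hecke algebra with quadratic relation $T_i^2=zT_i+1$. Let $\tau$ be the coefficient of the identity, and let $w_0$ be the longest permutation.

\begin{thmb}
Let $C$ be a union of $k\geq1$ graded planes meeting pairwise with index one, or any graded cone isotopic to such a union. Then
$$N_C(z)=z^{-k}\,\tau\big(T_{w_0}^4\big).$$
Moreover:
\begin{itemize}
\item[(i)] Exactly one self-expander $L_{\rm top}$ asymptotic to $C$ has a multiplicity of the top degree $k(k-2)$. It is connected. If it is regular, it has genus $(k-1)(k-2)/2$ and $k$ ends.
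\item[(ii)] Any self-expander asymptotic to $C$ which is smoothly embedded in $\C^2$ equals $L_{\rm top}$.
\item[(iii)] For an open and dense set of such unions of planes, the domain $\Sigma$ of $L_{\rm top}$ is connected.
\end{itemize}
\end{thmb}

For $k=1,2,3,4$ the polynomial is
\begin{gather*}
z^{-1},\qquad z^{-2}+1,\qquad z^{-3}+3z^{-1}+4z+z^3,\\
z^{-4}+6z^{-2}+19+36z^2+28z^4+9z^6+z^8 .
\end{gather*}
For $k=1$, every cone over a standard Legendrian unknot has exactly one self-expander, however far it is from a graph. For $k=2$ and distinct angles, the two terms are the planes and the Joyce--Lee--Tsui annulus. This is the theorem of Lotay and Neves, with the grading at infinity prescribed.

For $k=3$, a regular cone has nine self-expanders. One consists of three discs, three consist of a disc and an annulus, four are pairs of pants, and one has genus one. So the flow out of a cone need not be unique even when its topology and its grading are prescribed.

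\begin{rmk}
The perturbations in Theorem A(iii) range over all cones. We do not prove that a generic union of planes is regular, so for the planes themselves the count is with multiplicity. The polynomial in Theorem B is the ruling polynomial of the Legendrian $(k,k)$ torus link, which is a coefficient of its HOMFLY polynomial \cite{Ru,STZ}. We expect that $N_C$ is always the graded ruling polynomial of $\Lambda$, but we do not prove this.
\end{rmk}

Here is the idea of the proof. Like Lotay and Neves, we deform the cone. Their compactness theorem depends on area ratios being less than two. With more planes this fails, and we must allow self-expanders to become singular along the way. The task is to show that the count does not change when they do.

We first show that self-expanders project to pseudoholomorphic curves in a $4$-manifold, where they are locally multivalued solutions of a convex scalar variational problem. Near a singular point, we regard the $k$ values of the solution as the jumps of a filtration of $\F_q^k$. The Dirichlet problem for maps into the space of filtrations is convex, so each boundary filtration determines exactly one solution. We then show that the number of filtrations carried by a regular solution is a fixed multiple of $z^{-\chi}$, where $z=q^{1/2}-q^{-1/2}$. The sum of $z^{-\chi}$ over nearby solutions is therefore a count of boundary filtrations, and this count does not depend on the cone.

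Several ideas come from elsewhere. Variational problems with values in buildings go back to Gromov and Schoen \cite{GS}, and their relation to spectral curves is developed in \cite{KNPS}. The configurations of flags that we count are those of Shende, Treumann and Zaslow \cite{STZ} and of Casals and Zaslow \cite{CZ}. Legendrian cycles of the kind we use were studied by Bellettini \cite{Bel}. That a Floer-theoretic object should determine a unique self-expander is the principle behind \cite{IJO}, although we use no Floer theory. Signed counts with prescribed asymptotics appear in the work of Bernstein and Wang on self-expanding hypersurfaces \cite{BW}, and of Fine on minimal surfaces in $\mathbb H^4$ \cite{Fi}.

\vskip0.1in
{\bf Organization:} Section \ref{s.basic} sets up the pseudoholomorphic description. Section \ref{s.compact} studies the ends and proves compactness. Sections \ref{s.ext} and \ref{s.int} solve the Dirichlet problem away from and near the singular points, and Section \ref{s.count} counts filtrations. Section \ref{s.local} combines these results to describe all self-expanders near a given one. Section \ref{s.generic} proves generic regularity and completes Theorem A. Section \ref{s.planes} proves Theorem B.

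\section{Basic theory and notation}\label{s.basic}

Let $J,\omega,\Omega$ be the standard structures on $\C^2$. Put
$$\lambda=\langle J\x,\cdot\rangle,\qquad r=|\x|,\qquad h=1+r^2/2 .$$
Since $H=J\nabla\theta$, a Lagrangian is a self-expander exactly when $d\theta+\lambda=0$ on it.

Let $Y=\C^2\times\R$, with last coordinate $\vartheta$ and contact form $\alpha=d\vartheta+\lambda$. The contact plane at $(\x,\vartheta)$ projects isomorphically onto $\C^2$. It carries the orthogonal complex structure $I$ whose complex lines are the oriented Lagrangian planes of angle $\vartheta$.

A \emph{curve} in an open subset of $Y$ is a proper map from a Riemann surface which is tangent to $\ker\alpha$, is $I$-holomorphic, and is injective off a discrete set. Self-expanders are the curves in $Y$ on which $\x$ is proper. The \emph{singular points} of a curve are its multiple points and the images of its branch points.

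On a self-expander set $\L=\Delta+\langle\x,\nabla\cdot\rangle-2$. We have
\begin{equation}\label{ids}
\begin{gathered}
\Delta r^2=4+2|\x^\perp|^2,\qquad \Delta\theta+\langle\x,\nabla\theta\rangle=0,\\
\L h=0,\qquad \L e^{-r^2/2}=-(4+|\x^\perp|^2)e^{-r^2/2}.
\end{gathered}
\end{equation}
After multiplication by the area form these identities hold across branch points. In particular, no component of a self-expander is compact.

Under a Legendrian variation $V$ with $\alpha(V)=\phi$, the difference between the Lagrangian angle and $\vartheta$ has derivative $\frac12\L\phi$; see \cite[\S5]{LN}. We call solutions of $\L\phi=0$ \emph{Jacobi fields}.

\subsection*{The quotient}
The vector field $R=\partial_\vartheta+\frac12J\x$ has flow $(\x,\vartheta)\mapsto(e^{is/2}\x,\vartheta+s)$. It preserves $\alpha$, $I$ and $\Upsilon=e^{r^2/2-i\vartheta}\Omega$, and $\alpha(R)=h$. Let $\pi:Y\to X\cong\C^2$ be the quotient by this flow. Then $I$ descends to a real analytic almost complex structure on $X$, and curves project to $I$-holomorphic curves.

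The form $d(r^2/2)+i\lambda$ has type $(1,0)$ on $\C^2$, so $d\Upsilon=-i\alpha\wedge\Upsilon$. Hence $\alpha\wedge\operatorname{Im}\Upsilon=d\operatorname{Re}\Upsilon$ is closed. It follows that
$$\varpi=d(\alpha/h)\qquad\mbox{and}\qquad\sigma=\iota_R(\alpha\wedge\operatorname{Im}\Upsilon)$$
descend to closed forms on $X$. On contact planes they are positive multiples of $\omega$ and $\operatorname{Im}(e^{-i\vartheta}\Omega)$. Thus $\sigma\wedge\varpi=0$, the form $\sigma^2$ is a positive multiple of $\varpi^2$, and the complex lines of $I$ are the planes on which both forms vanish.

\subsection*{Charts}
Let $D\subset\R^2$ be a disc, and let $(y,\xi,t)$ be coordinates on $J^1D=D\times\R^2\times\R$, with contact form $dt-\xi\cdot dy$. We call $t$ the \emph{height}. Given $W(y,\xi)$ with $W_{\xi\xi}>0$, put
$$\eta=W_{\xi_1}dy_2-W_{\xi_2}dy_1 .$$
The planes on which $d\eta$ and $\sum d\xi_j\wedge dy_j$ vanish are the complex lines of an almost complex structure on $D\times\R^2$. We choose its sign so that complex lines which are graphs over $D$ are positively oriented. Curves in $J^1D$ are then defined as before. The fibres $\{y,t\mbox{ constant}\}$ are curves, and the $1$-jet of a function $f$ is a curve exactly when
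\begin{equation}\label{EL}
\Div W_\xi(y,\nabla f)=0 .
\end{equation}

\begin{lem}\label{chart}
Near any $p\in Y$ there are real analytic coordinates $(y,\xi,t)$ centred at $p$ in which $\alpha/h=dt-\xi\cdot dy$, $R=\partial_t$, and $I$ is defined by a real analytic $W$ as above. The tangent line of the fibre at $p$ can be prescribed.
\end{lem}
\begin{proof}
Solve the Cauchy--Riemann equation by the Cauchy--Kovalevskaya theorem, with initial values on a two-parameter family of parallel segments. This gives an analytic foliation by $I$-holomorphic discs near $\pi(p)$, with any prescribed tangent line there.

The leaves are Lagrangian for $\varpi$. The Darboux theorem for Lagrangian foliations gives $(y,\xi)$, and then $t$. As $\sigma$ is closed and vanishes on the leaves, we can write $\sigma=d(A_1dy_2-A_2dy_1)$. The relation $\sigma\wedge\varpi=0$ says that $A=W_\xi$ for some $W$, and the sign of $\sigma^2$ gives $\det W_{\xi\xi}>0$. Finally, adjust the orientation of $D$ and the sign of $W$.
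\end{proof}

We keep $W$ for $|\xi|\leq\rho$, replace it by its second order Taylor polynomial in $\xi$ for $|\xi|\geq2\rho$, and interpolate. For small $\rho$ this gives a smooth function on $\bar D\times\R^2$ with
\begin{equation}\label{Wbounds}
c\leq W_{\xi\xi}\leq c^{-1},\qquad |W_\xi|+|W_{y\xi}|\leq c^{-1}(1+|\xi|).
\end{equation}

A \emph{$k$-valued curve} over an open subset of $D$ is a curve in $\{|\xi|<\rho\}$ which is proper of degree $k$ over that subset, and whose projection to $X$ is injective off a discrete set. Such a curve is real analytic, so there is a discrete set $S$ with the following properties.
\begin{itemize}
\item Near each point outside $S$, the curve consists of the $1$-jets of $k$ solutions $f_1,\dots,f_k$ of \eqref{EL} with distinct gradients. We call them the \emph{sheets}.
\item Near each point outside $S$, the \emph{crossing set} $\bigcup_{i\neq j}\{f_i=f_j\}$ is empty or a single smooth arc.
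\item Near each point of $S$, the crossing set consists of finitely many arcs ending at that point and transverse to small circles about it.
\end{itemize}

Let $p$ be a singular point of a curve $L$. Choose the fibre transverse to the tangent cones of the branches at $p$. Distinct branches have distinct projections to $X$, since a Legendrian lift is determined by one point.

After shrinking the chart and rescaling $y$, we may assume that it is $U_p=\{|y|<5,\ |\xi|<\rho,\ |t|<\rho\}$. We may also assume that $L\cap U_p$ is a $k_p$-valued curve with $S=\{0\}$, that it lies in $\{|\xi|,|t|<\rho/2\}$, and that its crossing arcs are transverse to all circles about $0$. We call this a \emph{standard chart}. We write $D_s=\{|y|<s\}$.

\subsection*{Cycles}
An integer rectifiable $2$-cycle in $Y$ or $J^1D$ is \emph{holomorphic} if almost every tangent plane is a positively oriented complex line in the contact plane.

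\begin{prop}\label{cycles}
\begin{itemize}\item[]
\item[(a)] A holomorphic cycle on whose support $\vartheta$, respectively $t$, is bounded is a locally finite sum of curves with positive integer multiplicities.
\item[(b)] A sequence of holomorphic cycles with locally bounded mass has a subsequence converging to a holomorphic cycle. The supports converge locally in Hausdorff distance. The convergence is smooth wherever the limit is a smooth surface of multiplicity one.
\end{itemize}
\end{prop}
\begin{proof}
In (a), the projection to the $4$-dimensional quotient is proper on the support. The image is an integral cycle with positive complex tangent planes. By Rivi\`ere and Tian \cite{RT}, such a cycle is a pseudoholomorphic curve with multiplicities, provided the almost complex structure is locally compatible with a symplectic form. This always holds in dimension four \cite{Le}.

Over the smooth part of this curve, the contact distribution is a flat connection, and our cycle is tangent to its leaves. By the constancy theorem it is locally a finite sum of leaves. The connection extends over the normalization, and so do the leaves.

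For (b), holomorphic cycles are those semicalibrated by a fixed smooth $2$-form. This condition passes to limits, gives convergence of mass, and bounds the mean curvature locally. Now use the compactness theorem for integral currents, the monotonicity formula and Allard's theorem.
\end{proof}

\section{Ends and compactness}\label{s.compact}

We now control self-expanders near infinity, uniformly as the cone varies. The argument follows \cite[\S3]{LN}.

Fix a graded cone $C_0$ with link $\Lambda$. A conical neighbourhood of $C_0\setminus\{0\}$ is symplectomorphic to a neighbourhood of the zero section in $T^*(C_0\setminus\{0\})$, equivariantly under dilations \cite[\S4]{Jo1}. On the graph of $d\psi$ we have $\lambda=d(r\psi_r-2\psi)$, where $r$ now denotes the radius on $C_0$. We lift the graph to $Y$ by setting $\vartheta=2\psi-r\psi_r$. The self-expander equation becomes
\begin{equation}\label{endeq}
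\theta[\psi]=2\psi-r\psi_r .
\end{equation}
Here the angle $\theta[\psi]$ is a smooth elliptic function of the point of $\Lambda$, of $\nabla\psi/r$ and of $\nabla^2\psi$.

Cones near $C_0$ are the graphs of $dQ$, with $Q$ small and homogeneous of degree two. We identify such a cone with $Q\in C^\infty(\Lambda)$. We say that $\psi$ is \emph{$\delta$-small} if $|\nabla\psi|/r+|\nabla^2\psi|\leq\delta$.

\begin{lem}\label{smoothend}
For small $\delta$, let $\psi$ be a $\delta$-small solution of \eqref{endeq} near infinity with $\psi-Q=o(r^2)$. Then $\psi-Q$ is a smooth function of $(\x/r,r^{-2})$ up to $r=\infty$. In particular, the graph is asymptotic to the cone $Q$ and its second fundamental form is $O(1/r)$.
\end{lem}
\begin{proof}
The function $\Psi(\x,s)=2s\,\psi(\x/\sqrt{2s})$ solves $\Psi_s=\theta[\Psi]$ on an annulus of $C_0$ for small $s>0$. It has initial value $Q$, and its first two space derivatives are small. Its difference quotients solve linear parabolic equations whose principal coefficients are uniformly close to smooth ones. So the $W^{2,p}$ and Schauder estimates show that $\Psi$ is smooth up to $s=0$. Finally, $\psi-Q$ is the value of $(\Psi-Q)/2s$ at $(\x/r,1/2r^2)$.
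\end{proof}

\begin{lem}\label{ends}
Given $\delta>0$, there are $r_0$ and a neighbourhood of $C_0$ with the following property. Let $L$ be asymptotic to a cone $C=Q$ in this neighbourhood. Then $L$ is the union of a compact subset of $\{r\leq2r_0\}$ and the graph over $\{r\geq r_0\}$ of a $\delta$-small solution $\psi$ with $\psi-Q=o(r^2)$. Moreover, the area ratios of $L$ about the origin are at most those of $C$, and $\min\theta_C\leq\theta\leq\max\theta_C$.
\end{lem}
\begin{proof}
Since $\Div\x^\top\geq2$, the area ratios about the origin increase with the radius, and their limit is that of $C$. So Huisken's monotonicity formula applies to $\sqrt{2s}\,L$ starting from $s=0$.

Far from the origin, the Gaussian ratios of $C$ at bounded scales are at most $1+\varepsilon$, uniformly for $C$ near $C_0$. The same then holds for $\sqrt{2s}\,L$ with $s\leq1$. Hence $L$ has no branch points or double points far out, and White's theorem \cite{Wh} bounds its curvature and the derivatives of its curvature there.

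Now take $C_j\to C_0$, self-expanders $L_j$ asymptotic to $C_j$, and points $\x_j$ of $L_j$ tending to infinity. By monotonicity, the Gaussian ratio of $C_j$ with centre $\x_j$ and time scale $1/2$ is at least one. This forces a subsequence of $C_j-\x_j$ to converge to a plane through the origin. The same reasoning applies at all points of $L_j$ within bounded distance of $\x_j$. Thus $L_j-\x_j$ converges smoothly to this plane, with multiplicity one.

It follows that, outside a fixed ball, $L$ is a one-sheeted graph over some of the ends of $C$, with displacement and slope tending to zero uniformly. By Definition \ref{def}, every end occurs and $\theta-\theta_C\to0$. The lift determines $\psi=(\theta+r\psi_r)/2$, and so $\psi-Q=o(r^2)$. The bound on $\theta$ follows from \eqref{ids} and the maximum principle.
\end{proof}

\begin{prop}\label{compact}
Let $L_j$ be asymptotic to $C_j$, with $C_j\to C_0$. Then a subsequence converges to a self-expander $L_0$ asymptotic to $C_0$. The convergence holds as currents in $Y$, locally in Hausdorff distance, and smoothly with multiplicity one away from the singular points of $L_0$.
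\end{prop}
\begin{proof}
By Lemma \ref{ends} and the bound $|\nabla\theta|\leq r$, the cycles $L_j$ have bounded $\vartheta$ and locally bounded mass in $Y$. Apply Proposition \ref{cycles}. By Lemmas \ref{smoothend} and \ref{ends}, the limit is near infinity a multiplicity one graph asymptotic to $C_0$. Every component of the limit reaches infinity, and so has multiplicity one.
\end{proof}

\section{The exterior problem}\label{s.ext}

Fix a self-expander $L_0$ asymptotic to $C_0$, and disjoint standard charts at its finitely many singular points. Let $\Gamma_s$ be the part of $L_0$ lying over the circles $|y|=s$ in these charts. Let $M$ be $L_0$ minus its parts over the discs $D_1$. Then $M$ is a smooth embedded surface with boundary $\Gamma_1$, and each of its components is unbounded.

By the Legendrian neighbourhood theorem we identify a neighbourhood of $M$ in $Y$ with a neighbourhood of the zero section in $J^1M$. We can arrange that the function $v$ describing a nearby Legendrian is the change of height over $1\leq|y|\leq4$, and is the change of $\psi$ on the ends. We call $v$ \emph{$\delta$-small} if it is so on the ends and has $C^2$ norm at most $\delta$ on the rest of $M$. Fix a H\"older exponent $\gamma\in(0,1)$.

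\begin{prop}\label{exterior}
For every small $\delta$ there are $\kappa<1$, $K$, and a product of balls $\mathcal U$ about the origin in $C^3(\Lambda)\times C^{2,\gamma}(\Gamma_1)$ such that the following hold for $(Q,g),(Q,g')\in\mathcal U$.
\begin{itemize}
\item[(i)] There is exactly one $\delta$-small solution $v(Q,g)$ of the self-expander equation on $M$ with $v=g$ on $\Gamma_1$ and $v-Q$ bounded on the ends. It depends smoothly on $(Q,g)$.
\item[(ii)] The restriction $P_Q(g)=v(Q,g)|_{\Gamma_3}$ satisfies
\begin{align*}
\|P_Q(g)-P_Q(g')\|_{C^0}&\leq\kappa\|g-g'\|_{C^0},\\
\|P_Q(g)-P_Q(g')\|_{C^1}&\leq K\|g-g'\|_{C^0}.
\end{align*}
\end{itemize}
\end{prop}
\begin{proof}
Let $E$ be the Banach space of functions $v'$ in the unweighted space $C^{2,\gamma}(M)$ for which $rv'_r\in C^\gamma$ on the ends. Write $v=\zeta Q+v'$, where $\zeta$ is a cutoff equal to one near infinity. Since $rQ_r=2Q$, equation \eqref{endeq} and Lemma \ref{smoothend} show that the difference between the Lagrangian angle and $\vartheta$ is a smooth map of $(Q,v')\in C^3(\Lambda)\times E$ into $C^\gamma(M)$. Its derivative in $v'$ at the origin is $\frac12\L(a\,\cdot)$. Here $a>0$ equals $h$ near $\Gamma_1$ and equals $2$ on the ends.

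We claim that $\phi\mapsto(\L\phi,\phi|_{\Gamma_1})$ is an isomorphism from $E$ onto $C^\gamma(M)\times C^{2,\gamma}(\Gamma_1)$. Since $\L1=-2$, exhaustion gives a bounded solution for any data. The barrier $h+1$ shows that it is unique.

The function $2s\,\phi(\x/\sqrt{2s})$ solves the heat equation on $\sqrt{2s}\,M$ with source $-(\L\phi)(\x/\sqrt{2s})$. For $s\in[\frac14,\frac12]$ these surfaces have bounded geometry. The interior parabolic Schauder estimate for sources which are H\"older only in space \cite{Br} therefore gives $\phi\in C^{2,\gamma}$. The equation then gives $\langle\x,\nabla\phi\rangle\in C^\gamma$. On the ends $\x^\top$ differs from $r\partial_r$ by a vector field with bounded derivatives, so $\phi\in E$. This proves the claim, and the implicit function theorem gives existence and smooth dependence.

For uniqueness, the difference $d$ of two solutions is bounded, vanishes on $\Gamma_1$, and solves a linear elliptic equation $\L'd=0$. On the ends
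$$\L'=a^{ij}\nabla^2_{ij}+b\cdot\nabla+r\partial_r-2,\qquad |b|=O(1/r),$$
with $a^{ij}$ bounded. Elsewhere the coefficients of $\L'$ are within $O(\delta)$ of those of $\frac12\L(a\,\cdot)$. Thus $\L'(1/a)\leq-\frac12$ and $\L'(\zeta r^2)$ is bounded. For large $A$, the function $\zeta r^2+A/a$ is a positive strict supersolution tending to infinity. Hence $d=0$.

For (ii), the derivative of $P_Q$ at $g$ in the direction $\dot g$ is $\phi/h$ on $\Gamma_3$. Here $\phi$ is the bounded Jacobi field on the graph of $v(Q,g)$ with $\phi/h=\dot g$ on $\Gamma_1$. The maximum principle gives $|\phi|\leq\|\dot g\|_{C^0}\phi_1$, where $\phi_1$ corresponds to $\dot g=1$.

The Jacobi field $h-\phi_1$ vanishes on $\Gamma_1$ and tends to $+\infty$ on every end. So it is positive on $\Gamma_3$. By continuity, $\phi_1/h\leq\kappa<1$ on $\Gamma_3$ throughout a smaller $\mathcal U$. Interior estimates bound $\phi$ in $C^1$ near $\Gamma_3$ by a multiple of $\|\dot g\|_{C^0}$. Now integrate along the segment from $g$ to $g'$.
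\end{proof}

\section{The interior problem}\label{s.int}

In this section we work in one standard chart, with $W$ satisfying \eqref{Wbounds}. We solve a Dirichlet problem whose solutions are multivalued curves.

\subsection*{Filtrations}
Let $\F$ be the field with $q$ elements and let $V=\F^k$. A \emph{filtration} is a function $u:V\to\R\cup\{-\infty\}$, equal to $-\infty$ only at $0$, whose sublevel sets are subspaces. A basis $e$ \emph{splits} $u$ if
$$u\Big(\sum a_ie_i\Big)=\max\{u(e_i):a_i\neq0\}.$$
The unordered list of the numbers $u(e_i)$ is the \emph{spectrum} of $u$. If these numbers are distinct, then $u$ amounts to its spectrum together with a full flag.

We use the following elementary facts; compare \cite{GI}. Any two filtrations $u,u'$ are split by a common basis $e$. In such a basis
$$\|u-u'\|:=\max_{v\neq0}|u(v)-u'(v)|=\max_i|u(e_i)-u'(e_i)| .$$
For $s\in[0,1]$, let $[u,u']_s$ be the filtration split by $e$ with values $(1-s)u(e_i)+su'(e_i)$. Its sublevel set at $t$ is
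$$\sum_{(1-s)a+sb\leq t}\{u\leq a\}\cap\{u'\leq b\},$$
so it does not depend on $e$.

The ordered spectrum, the filtration $[u,u']_s$, and the filtrations induced on subspaces and quotients are all $1$-Lipschitz in the filtrations involved. The spectrum of $u$ is the union of the spectra induced on a subspace and on its quotient.

Let $O\subset D$ be a disc or an annulus. A map $u$ from $O$ to filtrations is of class $W^{1,2}$ if each function $u(v)$, $v\neq0$, is. If $f_1\leq\dots\leq f_k$ is its spectrum, its energy is
$$\mathcal E(u)=\int_O\sum_iW(y,\nabla f_i)\,dy .$$
On the set where a basis $e$ splits $u$, the integrand equals $\sum W(y,\nabla u(e_i))$ almost everywhere. There are only finitely many bases. So any computation involving two maps can be done on finitely many measurable sets, on each of which one basis splits both maps. We do this without further comment. A \emph{minimizer} is a map of least energy among maps with the same trace.

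\begin{lem}\label{minim}
Every $W^{1,2}$ map has the same trace as exactly one minimizer. Let $u,u'$ be minimizers, let $\psi\in\End V$ and let $a\in\R$. If
$$u'(\psi v)\leq u(v)+a\quad\mbox{for all }v$$
holds on $\partial O$, then it holds on $O$. In particular, $\sup_O\|u-u'\|\leq\sup_{\partial O}\|u-u'\|$.
\end{lem}
\begin{proof}
We have $|\nabla u(v)|\leq\max|\nabla f_i|$ almost everywhere, so the direct method gives existence.

If $u,u'$ are two minimizers with the same trace, compare them with $[u,u']_{1/2}$. Strict convexity gives $\nabla u(e_i)=\nabla u'(e_i)$ almost everywhere in a common splitting basis. Thus $\|u-u'\|$ has zero gradient and zero trace, and so vanishes.

For the second claim, consider $U(v,v')=\max\{u(v)+a,u'(v')\}$ on $V\oplus V$. The energy of any competitor for $U$ is the sum of the energies induced on $V\oplus0$ and on the quotient. So $U$ is a minimizer. The shear $(v,v')\mapsto(v,v'+\psi v)$ preserves $U(y)$ exactly when the stated inequality holds at $y$. It preserves the trace of $U$, so by uniqueness it preserves $U$.
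\end{proof}

\begin{dfn}
Let $L$ be a $k$-valued curve. An \emph{$L$-filtration} is a continuous map $u$ into filtrations of $V$ with two properties. Its spectrum at $y$ is the list of heights of $L$ over $y$, with multiplicity. Near each point outside $S$, it is split by a constant basis $e$ for which the $u(e_i)$ are the sheets.
\end{dfn}

\begin{lem}\label{object}
Let $L$ be a $k$-valued curve over a neighbourhood of $\bar O$. A map with the spectrum of $L$ is a minimizer if and only if it is an $L$-filtration.
\end{lem}
\begin{proof}
Let $u$ be an $L$-filtration. It is Lipschitz, because the sheets have bounded gradient.

First work in a small disc where a constant basis $e$ splits $u$. Any competitor induces $k$ scalar functions on the successive quotients of the flag of $e$. These have the same total energy as the competitor, and the same boundary values as the sheets. The sheets solve \eqref{EL}, so by convexity $u$ minimizes in this disc.

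Now let $u'$ be a competitor on $O$, and let $\zeta\geq0$ be Lipschitz. The right derivative of $\mathcal E([u,u']_{s\zeta})$ at $s=0$ is
\begin{equation}\label{firstvar}
\int\sum_iW_\xi\big(y,\nabla u(e_i)\big)\cdot\nabla\big(\zeta\,(u'(e_i)-u(e_i))\big),
\end{equation}
computed in common splitting bases. This is linear in $\zeta$. By a partition of unity, it is nonnegative whenever $\zeta$ has compact support in $O\setminus S$. Using logarithmic cutoffs at $S$ and Hardy's inequality at $\partial O$, we may take $\zeta=1$. Convexity then gives $\mathcal E(u')\geq\mathcal E(u)$.

Conversely, let $u$ be a minimizer with the spectrum of $L$. It is Lipschitz, so its flag is locally constant off the crossing set. Near a point outside $S$ at most two flags occur, and therefore a constant basis $e$ splits $u$ there. Each $u(e_i)$ minimizes the scalar energy and so is $C^1$. As the sheets have distinct gradients, each $u(e_i)$ is a sheet.
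\end{proof}

\begin{lem}\label{regular}
Let $u$ be a bounded minimizer on $O$. The graph of the $k$-valued map $G=\{(\nabla f_i,f_i)\}$ is a holomorphic cycle in $J^1O$. Its mass over a compact subset of $O$ is bounded in terms of that subset and $\mathcal E(u)$.
\end{lem}
\begin{proof}
For small $b\in\R^2$, the map $u^b=u(\cdot+b)$ is a minimizer for $W(\cdot+b,\cdot)$. Let $\zeta$ be a cutoff. Expression \eqref{firstvar} is nonnegative for the pair $(u,u^b)$ with weight $\zeta^2$. The same is true for the pair $(u^b,u)$ and the translated integrand. Add these two inequalities and put $d_i=u^b(e_i)-u(e_i)$. By \eqref{Wbounds},
$$\int\zeta^2\sum_i\big(d_i^2+|\nabla d_i|^2\big)\leq C|b|^2\int\Big(1+\sum_i|\nabla f_i|^2\Big).$$
Hence $G$ is locally a $W^{1,2}$ multiple valued map in the sense of Almgren.

The graph of a Lipschitz multiple valued map is an integral current with no interior boundary \cite{DS2}. Our $G$ agrees with maps of Lipschitz constant $O(j)$ off sets of measure $o(j^{-2})$ \cite[\S4]{DS1}. Since the domain has dimension two, their graphs converge in mass to the graph $T$ of $G$. So $T$ is an integer rectifiable cycle with the stated mass bound.

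Almost every tangent plane of $T$ is a positively oriented graph, and lies in the contact plane. As $\partial T=0$, it follows that $T(\phi\,\varpi)=0$ for all test functions $\phi$.

For a test function $\phi(y,t)$ and small $\varepsilon$, the map $u+\varepsilon\phi(y,u)$ still takes values in filtrations. Minimality gives $T(d\phi\wedge\eta)=0$. We may integrate by parts, because $\eta=O(1+|\xi|)$ and $T$ has finite mass over compact sets. Thus $T(\phi\,d\eta)=0$.

On the set where two branches of $G$ have the same height, they have almost everywhere the same gradient, and then also the same tangent plane. So the last two identities say that $\varpi$ and $d\eta$ vanish on almost every tangent plane of $T$.
\end{proof}

\subsection*{Perturbing the boundary values}
We need a fact about flags.

\begin{lem}\label{interval}
Let $f_1,\dots,f_k$ be continuous on $[0,1]$ and distinct at both ends. Suppose that any two agree at most once, and exchange order if they do. Let $u$ be a continuous path of filtrations with this spectrum. If a basis $e$ splits $u$ with $u(e_i)=f_i$ at both ends, then it does so on all of $[0,1]$.
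\end{lem}
\begin{proof}
Across a crossing time, the flag of $u$ moves a gallery distance at most the number of pairs which meet at that time. The total number of such pairs equals the distance between the two end flags. So the flags lie on a minimal gallery, and each jump is as large as possible. A minimal gallery stays in any apartment containing its ends \cite{AB}. Within the apartment of $e$, these jumps determine the flags.
\end{proof}

Now let $L_0$ be the given curve in its standard chart at $p$, with $k=k_p$. Let $\mathcal O_p$ be the finite set of $L_0$-filtrations over the chart. Cut the annulus $1\leq|y|\leq3$ into sectors, each containing one crossing arc in its interior. An element $o\in\mathcal O_p$ is the same as a choice of a flag along each cut, with consecutive flags in the relative position given by the crossing between them. On each sector, $o$ is split by a single basis.

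Let $v$ be a $C^1$-small function on the part of $L_0$ over this annulus, or over one circle in it. Define $o^v$ by keeping these bases and replacing the sheets $f_i$ by $f_i+v_i$. Then
\begin{equation}\label{sheetwise}
\sup\|o^v-o^{v'}\|=\sup|v-v'| .
\end{equation}
On each circle and in each sector, the functions $f_i+v_i$ satisfy the hypothesis of Lemma \ref{interval}.

Suppose that the $f_i+v_i$ are the sheets of a curve $L$. Then
\begin{equation}\label{annulus}
\mbox{the $L$-filtrations over the annulus are exactly the }o^v,\quad o\in\mathcal O_p .
\end{equation}
Indeed, follow an $L$-filtration across a sector along a circle missing $S$. Its flags form a gallery of reduced type, so the flags along the two cuts are in the same relative position as for $L_0$. This defines $o$, and Lemma \ref{interval} applies on every circle.

In the next statement $\Gamma_1$ and $\Gamma_3$ refer to this one chart.

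\begin{prop}\label{interior}
Let $o\in\mathcal O_p$ and let $f\in C^1(\Gamma_3)$ be small. Let $u_o(f)$ be the minimizer on $D_3$ with trace $o^f$.
\begin{itemize}
\item[(i)] Over $D_2$, the map $u_o(f)$ is an $L$-filtration for a $k$-valued curve $L\subset U_p$. As $f\to0$ in $C^1$, this curve converges to $L_0$, smoothly away from $p$.
\item[(ii)] Let $\mathcal I_o(f)\in C^\infty(\Gamma_1)$ be the resulting change of height over $|y|=1$. On this circle $u_o(f)=o^{\mathcal I_o(f)}$, and
$$\|\mathcal I_o(f)-\mathcal I_o(f')\|_{C^0}\leq\|f-f'\|_{C^0}.$$
\end{itemize}
\end{prop}
\begin{proof}
Take any sequence of boundary data tending to zero in $C^1$. Extending the data by a cutoff gives competitors of bounded energy. By Lemma \ref{object}, $o$ is a minimizer. So by Lemma \ref{minim} the minimizers converge uniformly to $o$.

By Lemma \ref{regular} and Proposition \ref{cycles}, a subsequence of their cycles $T_j$ converges to a sum of curves $T$, of finite mass over compact subsets of $D_3$. The gradients are bounded in $L^2$, so $T$ and $L_0$ agree on all forms $\phi(y,t)\,dy_1\wedge dy_2$. Being Legendrian, they can then differ only by components on which $y$ is constant. Such a component would be a whole fibre, of infinite mass. Hence $T=L_0$.

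By Hausdorff convergence, $T_j$ eventually misses $\{|\xi|=\frac34\rho\}$ over $\bar D_2$. Its part in $\{|\xi|<\frac34\rho\}$ has degree $k$, and so is all of $T_j$. Away from $p$ the convergence is smooth with multiplicity one. Each component of $T_j$ reaches the region near $|y|=2$, where the sheets have distinct gradients. Thus $T_j$ is a $k$-valued curve, and Lemma \ref{object} gives (i).

Along the cuts the heights are distinct, so uniform convergence shows that $u_o(f)$ has the flags of $o$ there. The first claim in (ii) now follows from Lemma \ref{interval}. The second follows from \eqref{sheetwise} and Lemma \ref{minim}.
\end{proof}

\section{Counting filtrations}\label{s.count}

Here we count the $L$-filtrations on a $k$-valued curve $L$. Throughout, $z=q^{1/2}-q^{-1/2}$. The \emph{mass} of a finite groupoid is the sum of $1/|\mathrm{Aut}|$ over its isomorphism classes. For $L$-filtrations up to change of basis, it is their number divided by $|\GL(V)|$.

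\subsection*{Braids}
The functional $\tau$ is a trace, and $\tau(T_vT_w)$ is $1$ if $vw=1$ and $0$ otherwise. For a positive braid $\beta$ on $k$ strands, of length $\ell(\beta)$, put
$$\mu(\beta)=z^{-k}\tau(T_\beta)\in\N[z,z^{-1}].$$
This depends only on the conjugacy class of $\beta$, and is multiplicative when braids are placed side by side.

Consider a circle in $D$, with angular coordinate $\varphi$, which misses $S$ and is transverse to the crossing set. It determines a positive braid $\beta$, in which each crossing reverses the groups of sheets that meet there. This is the braid traced by the points $(f_i,\partial_\varphi f_i)\in\R^2$, with clockwise twists counted as positive.

An $L$-filtration on the circle is a cyclic sequence of flags, with consecutive flags in these relative positions. By Iwahori's theorem, $q^{\ell(w)/2}T_w$ acts on functions on the flag variety as the incidence operator of relative position $w$. We take the trace of the product, and use that a Borel subgroup has order $q^{k(k-1)/2}(q-1)^k$. The $L$-filtrations on the circle then have mass
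\begin{equation}\label{circle}
q^{(\ell(\beta)-k^2)/2}\,\mu(\beta);
\end{equation}
compare \cite[\S6]{STZ}.

Let $\beta_y$ be the braid of a small circle about $y$. Germs of $L$-filtrations at $y$ correspond to $L$-filtrations on this circle. So their mass is \eqref{circle} with $\beta=\beta_y$.

\begin{lem}\label{local}
\begin{itemize}\item[]
\item[(a)] If all sheets have the same height at $y$, then $T_{\beta_y}$ is conjugate to $T_{w_0}^2T_{\beta'}$. Here $\beta'$ is the braid traced by the gradients $\nabla f_i$ on a small circle about $y$.
\item[(b)] If $L$ has no singular point over $y$, then $\mu(\beta_y)=z^{-n(y)}$, where $n(y)$ is the number of points of $L$ over $y$.
\end{itemize}
\end{lem}
\begin{proof}
(a) Use polar coordinates $(s,\varphi)$ about $y$, and let $w=f_i-f_j$ with $i\neq j$. We claim that $w\,\partial_sw>0$ wherever $\partial_\varphi w=0$ and $s$ is small.

If not, the curve selection lemma gives an arc ending at $y$ on which $\partial_\varphi w=0$ and $w\,\partial_sw\leq0$. On this arc $dw=\partial_sw\,ds$ does not vanish, and $w\to0$ at $y$. So $w$ and $\partial_sw$ have the same sign, a contradiction.

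Thus linear interpolation is an isotopy from the braid of $(f_i,\partial_\varphi f_i)$ to that of $(\partial_sf_i,s^{-1}\partial_\varphi f_i)$. In complex notation the latter points are $e^{-i\varphi}\nabla f_i$. The factor $e^{-i\varphi}$ contributes one positive full twist.

(b) By multiplicativity we may assume that all sheets have the same height at $y$. Distinct points of $L$ over $y$ then have distinct values of $\xi$.

A branch ramified to order $m\geq2$ is smooth and tangent to the fibre. So it is the graph of a map from $\xi$ to $y$, which is a branched cover of degree $m$. This map reverses orientation, since by \eqref{EL} a large Hessian has negative determinant. The $m$ gradients of this branch therefore rotate clockwise through $2\pi/m$.

Hence $T_{\beta'}$ is conjugate to a product of $l=k-n(y)$ distinct generators. Substituting $T_i=T_i^{-1}+z$ writes this product as $z^l$ plus a combination of elements $T_v^{-1}$ with $v\neq1$. For these elements
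$$\tau(T_{w_0}^2T_v^{-1})=\tau(T_{w_0}T_{w_0v^{-1}})=0 .$$
Also $\tau(T_{w_0}^2)=1$, and $T_{w_0}^2$ is central. So $\mu(\beta_y)=z^{l-k}$.
\end{proof}

\subsection*{The global count}
Given an $L$-filtration $u$ and $\psi\in\End V$, put
$$|\psi|_y=\max_{v\neq0}\big(u(y)(\psi v)-u(y)(v)\big).$$
In a splitting basis, this is the largest of the numbers $f_j-f_i$ for which $e_j$ occurs in $\psi e_i$. It is continuous in $y$.

\begin{lem}\label{nomax}
For $\psi\neq0$, the function $y\mapsto|\psi|_y$ has no interior local maximum with nonzero value.
\end{lem}
\begin{proof}
At such a maximum outside $S$, some $f_j-f_i$ with $i\neq j$ would have a local maximum. But the sheets have distinct gradients. A maximum at a point of $S$ would therefore be strict. This contradicts Lemmas \ref{minim} and \ref{object} on a small disc.
\end{proof}

The next proposition says that the mass is a product of local factors. The point is that Lemma \ref{nomax} removes all obstructions to gluing.

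\begin{prop}\label{count}
Let $\bar O$ be a closed disc whose boundary misses $S$ and is transverse to the crossing set, with braid $\beta$. Triangulate $\bar O$ compatibly with $S$ and the crossing set, and pick a point $y_c$ in each open cell $c$. The $L$-filtrations over $\bar O$ have mass
$$q^{(\ell(\beta)-k^2)/2}\prod_c\mu(\beta_{y_c})^{(-1)^{\dim c}} .$$
If $L$ has no singular points over $\bar O$, this equals $q^{(\ell(\beta)-k^2)/2}z^{-\chi(L|_{\bar O})}$.
\end{prop}

Only the factors at points of $S$ can vanish, and these occur with exponent $+1$.

\begin{proof}
Fix an isomorphism class of germ at each point of $S\cap\bar O$. Outside $S$, all germs at a given point are isomorphic. So local systems of $\F$-vector spaces equipped with $L$-filtrations having these germs form a gerbe $\mathfrak M$ on $\bar O$. Let $\mathcal A$ denote its sheaves of automorphisms. We shall prove that
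\begin{equation}\label{euler}
\operatorname{mass}\mathfrak M(\bar O)=\prod_c|\mathcal A_{y_c}|^{-(-1)^{\dim c}} .
\end{equation}

We use the following standard fact \cite{Gi}. A gerbe banded by an abelian sheaf $\mathcal K$ with $H^2(\mathcal K)=0$ has a global object, and its global objects have mass $|H^1(\mathcal K)|/|H^0(\mathcal K)|$. If $\mathcal K$ is also constructible, this ratio is $\prod_c|\mathcal K_{y_c}|^{-(-1)^{\dim c}}$, for any triangulation adapted to $\mathcal K$.

For $a\geq0$, let $\mathfrak n_a$ be the sheaf with stalks $\{\psi:|\psi|_y<-a\}$. Then $1+\mathfrak n_a$ is normal in $\mathcal A$, and $\mathfrak n_a\mathfrak n_b\subset\mathfrak n_{a+b}$. Let $\mathfrak M_a$ be the quotient of $\mathfrak M$ by $1+\mathfrak n_a$. For large $a$ we have $\mathfrak M_a=\mathfrak M$.

\medskip
\noindent{\bf First step:} the gerbe $\mathfrak M_0$. Let $\Sigma'$ be the part of the domain of $L$ over $\bar O$. An automorphism acts by a scalar on each sheet, and these scalars are locally constant on $\Sigma'$. This maps $\mathcal A$ to the direct image of the constant sheaf $\F^\times$ on $\Sigma'$.

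Each $f_i-f_j$ changes sign where it vanishes. So outside $S$, an automorphism of a germ has no entries between distinct sheets of equal height. The map is therefore onto outside $S$, with kernel $1+\mathfrak n_0$. The kernel is the same at a point of $S$, as we see by applying Lemma \ref{minim} to $g-1$ on a small disc, for $g$ in the kernel.

Thus $\mathcal A/(1+\mathfrak n_0)$ is abelian. Its second cohomology is $H^2(\Sigma',\F^\times)$, which vanishes because each component of $\Sigma'$ has boundary. So the analogue of \eqref{euler} holds for $\mathfrak M_0$.

\medskip
\noindent{\bf Second step:} passing from $\mathfrak M_a$ to $\mathfrak M_{2a}$, for $a>0$. The lifts of a global object of $\mathfrak M_a$ form a gerbe. It is banded by a constructible sheaf of vector spaces $\mathcal K$, locally equal to $\mathfrak n_a/\mathfrak n_{2a}$. We claim that $H^2(\bar O,\mathcal K)=0$.

By Verdier duality, a nonzero class would give a nonzero morphism $\phi:\mathcal K\to\F$ whose stalks vanish on $\partial O$. Put
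$$b(y)=\max\{-|g|_y:\ g\in(\mathfrak n_a)_y,\ \phi_y(g)\neq0\},$$
with $b(y)=a$ if $\phi_y=0$. For $y$ near $y_0$, any $g$ outside $(\mathfrak n_a)_{y_0}$ has $-|g|_y\leq a+o(1)$. Hence $b$ is continuous, and it attains a maximum greater than $a$ at an interior point $y_0$.

Extend $\phi_{y_0}$ to a functional $g\mapsto\tr(\psi g)$ on $\End V$. Computing in a splitting basis gives
$$|\psi|_y=\max\{-|g|_y:\tr(\psi g)\neq0\}.$$
So $b(y)=|\psi|_y$ near $y_0$, which contradicts Lemma \ref{nomax}. This proves the claim.

Write $\int\cdot\,d\chi$ for the alternating sum over the cells of an adapted triangulation. Applying the claim finitely many times, we obtain
$$\operatorname{mass}\mathfrak M(\bar O)=q^{-\int\dim\mathfrak n_a\,d\chi}\operatorname{mass}\mathfrak M_a(\bar O)\qquad\mbox{for all }a>0 .$$

\medskip
\noindent{\bf Third step:} letting $a\to0$. The dimension of $\mathfrak n_a$ counts the pairs of sheets with $f_i-f_j>a$. By subanalytic triviality, the family of level sets of these differences is a product over $(0,a]$ when $a$ is small. A half-open interval has $\int1\,d\chi=0$. Hence
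$$\int\dim\mathfrak n_a\,d\chi=\int\dim\mathfrak n_0\,d\chi$$
for small $a$, and the sheaves $\mathcal K$ then have Euler characteristic zero.

They also have $H^0(\mathcal K)=0$. Indeed, if $g$ is a nonzero section, then $-|g|_y$ attains a minimum in $(a,2a]$ on the compact support of $g$. By Lemma \ref{nomax} this happens on $\partial O$. So some $(f_i-f_j)|_{\partial O}$ has a critical value in $(a,2a]$, which is impossible for small $a$.

Thus $\mathcal K$ is acyclic, and $\mathfrak M_{2a}(\bar O)\to\mathfrak M_a(\bar O)$ is an equivalence for all small $a$. Since $\mathfrak n_0=\bigcup_a\mathfrak n_a$ and $\bar O$ is compact, $\mathfrak M_0(\bar O)$ is the direct limit of these groupoids. Together with the first two steps, this proves \eqref{euler}.

\medskip
Now sum \eqref{euler} over the choices of germs at $S$. Local systems on $\bar O$ are trivial, so the left side becomes the required mass. The right side becomes the alternating product of the masses of germs, which are given by \eqref{circle}.

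It remains to compute $\int\ell(\beta_y)\,d\chi$. Consider an edge along which $j$ pairs of sheets cross. It contributes $-2j$. It also contributes $j$ at each interior endpoint and $2j$ at each endpoint on $\partial O$. The total is therefore $\ell(\beta)$, which gives the first formula. The second follows from Lemma \ref{local}(b), since $\int n\,d\chi=\chi(L|_{\bar O})$.
\end{proof}

\begin{lem}\label{nonzero}
We always have $\mu(\beta_y)\neq0$. Consequently, every $k$-valued curve carries an $L$-filtration over any disc as in Proposition \ref{count}.
\end{lem}
\begin{proof}
We must show that a germ of an $L$-filtration exists at $y$. Taking direct sums, it is enough to treat a single branch. For an immersed branch, use Lemma \ref{local}(b).

In general, let $F(\zeta)$ parametrize the projection of the branch to $X$. For small $b\in\R^4$, solve the Cauchy--Riemann equation with initial values $F(\zeta)+b\zeta$ for real $\zeta$. This gives discs $F_b$ of a fixed size, and $(b,\zeta)\mapsto\partial_{\operatorname{Re}\zeta}F_b(\zeta)$ is a submersion near the origin. By Sard's theorem, $F_b$ is an immersion on a fixed small disc for almost every small $b$.

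The lift of $F_b$ has germs at every point, because all its branches are immersed. By Proposition \ref{count} it carries a filtration over a small disc about $y$. The boundary braid of this disc is $\beta_y$ when $b$ is small. So $\mu(\beta_y)\neq0$ by \eqref{circle}.
\end{proof}

\section{Local structure}\label{s.local}

We now describe all self-expanders near a given one $L_0$, in the notation of Sections \ref{s.ext} and \ref{s.int}. For each singular point $p$, let $\beta_p$ be the braid of a circle about the origin in its standard chart. Define
\begin{equation}\label{mult}
m_{L_0}=z^{-\chi(M)}\prod_p\mu(\beta_p).
\end{equation}
This lies in $\N[z,z^{-1}]$ and is nonzero by Lemma \ref{nonzero}. It equals $z^{-\chi(L_0)}$ when $L_0$ is regular. That it does not depend on the charts will follow from Theorem \ref{structure} and Proposition \ref{generic}.

For the moment fix $q$. Take $\delta$ in Proposition \ref{exterior} so small that \eqref{annulus} applies to $\delta$-small functions. Let $\delta_1$ be less than the radius of the ball of boundary data in $\mathcal U$. Choose $\delta_2$ so that, whenever $\|f\|_{C^1}\leq2K\delta_2$, Proposition \ref{interior} applies and gives $\|\mathcal I_o(f)\|_{C^{2,\gamma}}\leq\delta_1$. Put
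$$\mathcal G=\{g\in C^{2,\gamma}(\Gamma_1):\|g\|_{C^{2,\gamma}}\leq\delta_1,\ \|g\|_{C^0}\leq\delta_2\}.$$

We say that $L$ is \emph{close} to $L_0$ if it is the union of a $\delta$-small graph over $M$ with boundary data in $\mathcal G$ and, for each $p$, a $k_p$-valued curve over $D_2$ in $U_p$. These pieces are required to agree over $1\leq|y|<2$. By Lemma \ref{ends}, any sequence converging to $L_0$ as in Proposition \ref{compact} is eventually close to $L_0$.

\begin{thm}\label{structure}
For $C$ near $C_0$, let $\mathcal N(C)$ be the set of self-expanders asymptotic to $C$ and close to $L_0$. Then $\mathcal N(C)$ is finite, its elements converge to $L_0$ as $C\to C_0$, and $\mathcal N(C_0)=\{L_0\}$. If all its elements are regular, then
$$\sum_{L\in\mathcal N(C)}z^{-\chi(L)}=m_{L_0}.$$
\end{thm}
\begin{proof}
If $L_0$ is regular, this follows from Proposition \ref{exterior}(i) and Lemma \ref{smoothend}. Otherwise let $o=(o_p)\in\prod_p\mathcal O_p$, and let $\mathcal I_o$ act chart by chart. Let $Q$ represent $C$.

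We have $P_Q(0)\to0$ in $C^1$ as $Q\to0$. So by Propositions \ref{exterior} and \ref{interior}, for small $Q$ the map $\mathcal I_o\circ P_Q$ sends $\mathcal G$ to itself and is a $\kappa$-contraction in the $C^0$ norm. The set $\mathcal G$ is complete in this norm. Hence there is a unique fixed point $g_o$. It is zero when $Q=0$, and tends to zero with $Q$.

Let $v=v(Q,g_o)$. In the chart at $p$, the minimizer $u_{o_p}(P_Q(g_o))$ agrees with $o_p^v$ on both boundary circles of the annulus $1\leq|y|\leq3$. By Lemma \ref{object}, $o_p^v$ is also a minimizer on this annulus. So the two coincide there.

The interior curves therefore join the graph of $v$ to form a self-expander $L$. It is asymptotic to $C$ by Lemma \ref{smoothend}, is close to $L_0$, and converges to $L_0$ as $Q\to0$. It comes with an $L$-filtration over $\bar D_3$ in each chart.

Conversely, let $L\in\mathcal N(C)$ be given together with such filtrations. By Lemmas \ref{smoothend} and \ref{ends} and Proposition \ref{exterior}(i), its exterior part is the graph of $v=v(Q,g)$ for some $g\in\mathcal G$. By \eqref{annulus}, the filtrations equal $o_p^v$ on the annuli for a unique $o$. By Lemma \ref{object}, they are the minimizers $u_{o_p}(P_Q(g))$. Thus $g=\mathcal I_o(P_Q(g))$, that is, $g=g_o$.

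We have obtained a bijection
$$\prod_p\mathcal O_p\ \longleftrightarrow\ \bigsqcup_{L\in\mathcal N(C)}\ \prod_p\{L\mbox{-filtrations over }\bar D_3\mbox{ in }U_p\}.$$
By Lemma \ref{nonzero}, every $L$ contributes to the right side. This proves the first three assertions.

Now suppose that all $L\in\mathcal N(C)$ are regular. Count the left side by \eqref{circle}. Count the right side by Proposition \ref{count}, using discs of generic radius slightly less than $3$, whose boundary braids are the $\beta_p$. The powers of $q$ cancel, and we get
$$\prod_p\mu(\beta_p)=\sum_L\prod_pz^{-\chi(L\cap U_p\cap\{|y|\leq1\})} .$$
Multiplying by $z^{-\chi(M)}$ gives the stated identity at $z=q^{1/2}-q^{-1/2}$.

The field entered the choice of constants only through Proposition \ref{interior}. We claim that these choices can be made independently of $q$, so that the identity holds for every prime power $q$ and the same $C$. Indeed, the constants in Lemma \ref{regular} and the bound on the energies of competitors depend only on $k$, $W$ and the sheets. Lemma \ref{minim} has no constants. So the sequence argument proving Proposition \ref{interior} works equally well when $q$ and $o$ vary along the sequence. The identity thus holds for infinitely many values of $z$, and is an identity of Laurent polynomials.
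\end{proof}

\section{Generic regularity}\label{s.generic}

Our goal here is to show that singular points disappear for generic cones. First we show that varying the cone produces enough Jacobi fields.

Let $L$ be a self-expander with domain $\Sigma$, and let $\dot Q$ be a variation of its cone. There is a unique Jacobi field $\phi$ on $\Sigma$ with $\phi-2\dot Q$ bounded on the ends. Existence follows by exhaustion, since $\L\dot Q$ is bounded on the ends. Uniqueness and continuous dependence on $\dot Q$ hold because $\phi/h$ satisfies the maximum principle. As in Proposition \ref{exterior}, $\phi-2\dot Q$ has bounded gradient on the ends.

\begin{lem}\label{runge}
Given distinct points $a,b\in\Sigma$, some $\dot Q$ gives $(\phi/h)(a)\neq(\phi/h)(b)$. Given $a\in\Sigma$, some $\dot Q$ gives $d(\phi/h)(a)\neq0$.
\end{lem}
\begin{proof}
Suppose not. Then there is a nonzero distribution $\nu$ of order at most one, supported at these points, which annihilates every such $\phi$.

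Solve $e^{r^2/2}\L G\,dA=\nu$ as follows. Cut off a local solution, with the cutoff varying away from branch points. Then correct the error by exhaustion, using the supersolution $e^{-r^2/2}$ from \eqref{ids} as a barrier. The result is locally integrable. On the ends $G=e^{-r^2/2}g$, where $g$ is bounded, $|\nabla g|=O(r)$, and
$$\Delta g-\langle\x,\nabla g\rangle-4g=|\x^\perp|^2g=O(r^{-2})\,g .$$

By Lemma \ref{smoothend}, $|\nabla r|=1+O(r^{-4})$ and $\nabla^2r^2$ equals twice the metric up to $O(r^{-2})$. So the ends are weakly conical in the sense of Bernstein, and \cite[Theorem 1.2]{Ber} applies after rescaling by $\sqrt2$, with eigenvalue parameter $-2$. It gives the following.
\begin{itemize}
\item There is $g_\infty\in L^2(\Lambda)$ such that $r^4g\to g_\infty$ and $r^4|\nabla g|\to0$ in $L^2(\Lambda)$, along a sequence of level circles of $r$ tending to infinity.
\item If $g_\infty=0$, then $g$ vanishes near infinity.
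\end{itemize}

Green's formula on these circles, with outward conormal $n$, gives
$$0=\nu(\phi)=\lim\oint\big(\phi\,\partial_ng-r|\nabla r|\,\phi g-g\,\partial_n\phi\big)=-2\int_\Lambda g_\infty\dot Q .$$
This holds for all $\dot Q$, so $g_\infty=0$ and $G$ vanishes near infinity. Every component of $\Sigma$ has an end, so unique continuation gives $G=0$. This contradicts $\nu\neq0$.
\end{proof}

We use the Sard--Smale theorem in the following form.

\begin{lem}\label{sard}
Let $\Phi(c,e)$ be a smooth map of Banach spaces, with $c$ in a separable Banach space $B$ and $D_e\Phi$ Fredholm. Each zero of $\Phi$ has a neighbourhood in which the zeros with $\operatorname{im}D_c\Phi\not\subset\operatorname{im}D_e\Phi$ project to a meagre subset of $B$.
\end{lem}
\begin{proof}
By Lyapunov--Schmidt reduction we may assume that $e$ and the values of $\Phi$ lie in finite dimensional spaces. Consider those of the zeros in question at which $D\Phi$ has a given rank $j$. Near one of them, $j$ independent components of $\Phi$ define a manifold on which the projection to $B$ is Fredholm.

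At each nearby such zero, the tangent space of this manifold is $\ker D\Phi$. By hypothesis, this does not project onto $B$. So these zeros are critical points of the projection, and the Sard--Smale theorem applies. Countably many such manifolds suffice.
\end{proof}

\begin{prop}\label{generic}
Regular cones are dense.
\end{prop}
\begin{proof}
Fix a cone with link $\Lambda$. Choose a separable Banach space $B$ which is continuously and densely included in $C^\infty(\Lambda)$. Small elements of $B$ represent cones, and we show that those which are not regular form a meagre set.

Consider triples consisting of such a cone, a complex structure on a fixed smooth surface of finite type, and a parametrization of a self-expander asymptotic to the cone. We use the $C^\infty_{\rm loc}$ topology on the last two entries. There are countably many surfaces, and the space of triples is second countable. So it suffices to treat triples near a given one.

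Let $L_0$ be the given self-expander. By Proposition \ref{compact}, nearby triples define self-expanders close to $L_0$. Their parts over each $\bar D_3$ are parametrized by discs, one for each branch of $L_0$. They can be described by data $(Q,g,(F_b))$. Here $g\in C^{2,\gamma}(\Gamma_1)$, and each $F_b$ lies in the Banach manifold of $C^{2,\gamma}$ $I$-holomorphic discs in $X$ near the corresponding disc of $L_0$. The data satisfy two equations.
\begin{itemize}
\item The boundary of $F_b$ lies in the surface
$$\{|y|=3,\ \xi\cdot\partial_\varphi y=\partial_\varphi(f+P_Q(g))\},$$
where $f$ runs through the sheets of the branch. We lift $F_b$ to $Y$ so that its boundary height is $f+P_Q(g)$.
\item The heights of these lifts over $|y|=1$ are $f+g$.
\end{itemize}

The surface in the first equation is totally real, because each of its tangent planes meets the fibre direction in a real line. So the first equation is an elliptic Riemann--Hilbert condition \cite[Appendix C]{MS}. By interior regularity, the system is smooth, and its linearization in $(g,(F_b))$ differs by a compact operator from the direct sum of these Riemann--Hilbert operators and the identity. Hence this linearization is Fredholm.

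Suppose that a variation $\dot Q$ extends to a solution of the linearized system at some self-expander. We obtain Legendrian variations $V$ of the exterior part and of the discs. The Jacobi fields $\alpha(V)$ agree on the boundaries of the overlapping annuli, and hence on these annuli. So they define the Jacobi field $\phi$ associated with $\dot Q$.

If $F$ denotes the parametrization, then linearizing the Legendrian condition gives
$$d(\phi/h)=-\varpi(V,dF).$$
Thus $d(\phi/h)$ vanishes at every branch point. By Lemma \ref{runge} and the density of $B$, some variation in $B$ does not extend if a branch point is present. By Lemma \ref{sard}, branch points occur only for a meagre set of cones.

For double points, add two distinct interior points $a,b$ of the discs to the unknowns, and add the equation $F(a)=F(b)$ in $Y$. The system is still Fredholm. Applying $\alpha/h$ to the linearization of the new equation gives $(\phi/h)(a)=(\phi/h)(b)$. We conclude in the same way.
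\end{proof}

\begin{proof}[Proof of Theorem A]
Fix $C_0$. By Proposition \ref{compact}, the self-expanders asymptotic to $C_0$ form a compact set. By Theorem \ref{structure} this set is discrete, and hence finite. Together with \eqref{mult}, this gives (i).

By the same two results, when $C$ is near $C_0$, each self-expander asymptotic to $C$ is close to exactly one self-expander asymptotic to $C_0$. If $C_0$ is regular, it follows that $C$ is regular. With Proposition \ref{generic}, this gives (iii).

For any $C_0$, Theorem \ref{structure} gives $N_C=N_{C_0}$ for all regular $C$ near $C_0$. Regular cones are dense, so $N$ is locally constant. This is (ii).
\end{proof}

\section{Unions of planes}\label{s.planes}

To prove Theorem B we deform the planes until they are special Lagrangian. There we find only one self-expander, and the whole count is its multiplicity.

\subsection*{The count}
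Let $P_1,\dots,P_k$ have angles $\theta_1,\dots,\theta_k$ and meet pairwise with index one. For $s\in[0,1]$, consider the planes $e^{-is\theta_j/2}P_j$, with angles $(1-s)\theta_j$.

For each pair, the numbers $\phi_1,\phi_2$ change linearly in $s$. They end at $(\pi\pm(\phi_1-\phi_2))/2$, and so stay in $(0,\pi)$. The planes therefore remain transverse. By Theorem A, we may compute $N_C$ when $C$ is a union of $k$ distinct planes of angle zero.

Let $L$ be asymptotic to this cone. By Lemma \ref{ends}, $\theta=0$ on $L$. So $\lambda$ vanishes on $L$, which means that $\x^\perp=0$. Thus $L$ is a cone, and $L=C$. For $k=1$ we get $N_C=z^{-1}$.

For $k\geq2$, the only singular point is the origin, and $M$ consists of $k$ annuli. In a standard chart the sheets are smooth and pairwise transverse, so $\nabla f_i=S_iy+o(|y|)$ with distinct symmetric matrices $S_i$.

After a linear change of $y$ we may assume that $W_{\xi\xi}(0,0)$ is scalar. By \eqref{EL}, the differences $S_i-S_j$ are then trace-free, and so act as complex antilinear maps. The gradients therefore make one positive full twist. By Lemma \ref{local}(a) and \eqref{mult},
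$$N_C=z^{-k}\tau(T_{w_0}^4).$$

Write $T_{w_0}^2=\sum_wc_w(z)T_w$. Then $c_w=c_{w^{-1}}$, and so $\tau(T_{w_0}^4)=\sum_wc_w^2$. For $k=3$ the coefficients $c_w$ are $1,z,z,z^2,z^2,z^3+z$.

In general, multiply $T_{w_0}$ by the $k(k-1)/2$ generators in a reduced word for $w_0$. Each multiplication raises the degree in $z$ by at most one, and does so only when the basis element stays the same. So the only term of degree $k(k-1)/2$ in $T_{w_0}^2$ is $z^{k(k-1)/2}T_{w_0}$. The leading term of $N_C$ is therefore $z^{k(k-2)}$, with coefficient one.

\subsection*{The top self-expander}
Multiplicities have nonnegative integer coefficients. So exactly one self-expander $L_{\rm top}$ has a multiplicity of degree $k(k-2)$.

Suppose that it were a disjoint union of two self-expanders, with $k_1$ and $k_2$ ends. Their cones are again of the type in Theorem B. By \eqref{mult}, the degree would be at most
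$$k_1(k_1-2)+k_2(k_2-2)<k(k-2).$$
So $L_{\rm top}$ is connected. If it is regular, then $-\chi=k(k-2)$, which gives the genus. This proves (i).

Now let $L$ be smoothly embedded in $\C^2$. It is regular, so $m_L=z^{-\chi(L)}$. Since $J$ identifies its tangent and normal bundles, $-\chi(L)$ equals the linking number of $\Lambda$ with its Reeb push-off \cite{Ch}. This number is an isotopy invariant. For $k$ special Lagrangian planes of the same angle, each component contributes $-1$ and each ordered pair of components contributes $+1$. Hence $-\chi(L)=k(k-2)$ and $L=L_{\rm top}$. This proves (ii).

For (iii), divide the $k$ planes into two nonempty groups. Let $Z$ be the set of configurations for which some self-expander of the first group meets some self-expander of the second group in $Y$. By Lemma \ref{ends} and Proposition \ref{compact}, $Z$ is closed.

Move the first group by the flow of $R$ for time $s$. Its finitely many self-expanders move by the same flow, so their projections to $X$ do not change. These projections share no component with those coming from the second group. Otherwise two of the planes would be related by the flow of $R$, and such planes do not meet with index one. So the projections meet in a countable set, and the configuration lies in $Z$ for only countably many $s$. Thus $Z$ is nowhere dense.

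Outside the finitely many sets $Z$, a self-expander with disconnected domain is disconnected in $Y$. By (i), it is not $L_{\rm top}$. This proves (iii) and completes the proof of Theorem B. \hfill$\square$

\end{document}
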